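\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\Av}{Av}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{On sums of two squares of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P32, 11B30, 11N36.}
\keywords{Waring--Goldbach problem, Gowers norms, half-dimensional sieve.}

\begin{abstract}
We construct a set of moduli, with reciprocal sum at least a fixed negative power of $\log N$, such that for every $A$ all but $O(N(\log N)^{-A})$ of their admissible multiples up to $N$ are sums of two squares of primes. We deduce that the exceptional set for sums of three squares and a cube of primes has size $O(N^{1/6}(\log N)^{-A})$, which is beyond the square-root barrier. In particular, every large $n\equiv 3,5\pmod 6$ is a sum of three squares, a cube and a sixth power of primes.
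\end{abstract}

\maketitle

\section{Introduction}

Let
\[
 \mathcal M=\big\{m\in\mathbb N:\ m\equiv 2\ (\mathrm{mod}\ 24),\ \ m\not\equiv\pm1\ (\mathrm{mod}\ 5),\ \ p\nmid m\text{ for all }p\equiv 3\ (\mathrm{mod}\ 4)\big\}.
\]
The sum of the squares of two distinct primes exceeding $5$ always lies in $\mathcal M$. The converse fails for almost all elements of $\mathcal M$, since only $O(N(\log N)^{-2})$ integers up to $N$ are sums of two squares of primes. For this reason, the study of exceptional sets has been confined to three or more squares. It began with Hua \cite{Hua}. Harman and Kumchev \cite{HK} bounded the exceptional set for three squares of primes by $N^{17/20+\epsilon}$, and Kumchev and Zhao \cite{KZ} bounded that for four squares by $N^{11/32}$.

Very recently, Green and Peluse \cite{GP} showed that the exceptional set for four squares is finite. They report that a related proof was found simultaneously by Ding, Li, Liu, Sun and Zhao. The idea in \cite{GP} is to make $p_1^2+p_2^2$ divisible by a product $D$ of many primes $p\equiv1\pmod 4$, and to average over the factorizations of $D$ in $\Z[i]$. Cauchy's inequality then leads to four linear forms, which are controlled by the Gowers $U^3$ norm. Moduli of this kind also appear in the work of Sun \cite{Sun}, and much earlier Erd\H os \cite{Erdos} used them to find integers with many representations as $p_1^2+p_2^2$.

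In this paper we obtain an exceptional set estimate for two squares of primes. It holds in a subset of $\mathcal M$ whose density is a fixed power of $1/\log N$, and it saves every power of $\log N$.

\begin{theorem}\label{thm1}
There is an absolute constant $c_0$ with the following property. For each large $N$ there is a set $\mathcal D=\mathcal D(N)$ of squarefree integers $D\le\exp((\log N)^{1/15})$, composed of primes $p\equiv 1\pmod 4$ exceeding $\exp((\log N)^{1/40})$, such that
\begin{equation}\label{recip}
 \sum_{D\in\mathcal D}\frac1D\ge(\log N)^{-c_0}
\end{equation}
and, for every fixed $A>0$, all but $O_A(N(\log N)^{-A})$ of the integers $m\in\mathcal M\cap[1,N]$ that have a divisor in $\mathcal D$ are sums of two squares of primes.
\end{theorem}

What matters here is that neither $c_0$ nor $\mathcal D$ depends on $A$. To find a sum of two squares of primes in a given set, it therefore suffices to find in it $N(\log N)^{-O(1)}$ elements of $\mathcal M\cap[1,N]$ with a divisor in $\mathcal D$. This is a half-dimensional sieve problem, in which the two primes no longer appear. We solve that problem in one case, and obtain the following result. Let $E(N)$ be the number of positive integers $n\le N$, with $n\equiv\pm2\pmod 6$, that are not of the form $p_1^2+p_2^2+p_3^2+p_4^3$.

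\begin{theorem}\label{thm2}
For every fixed $A>0$, one has
\[
 E(N)\ll_A N^{1/6}(\log N)^{-A}.
\]
\end{theorem}

If $n\equiv3,5\pmod 6$ is large, then $\gg n^{1/6}/\log n$ of the numbers $n-p^6$ are positive and congruent to $\pm2$ modulo $6$. By Theorem \ref{thm2}, they cannot all be exceptional.

\begin{corollary}\label{cor}
Every sufficiently large integer $n\equiv3,5\pmod 6$ can be written as
\begin{equation}\label{22236}
 n=p_1^2+p_2^2+p_3^2+p_4^3+p_5^6 .
\end{equation}
\end{corollary}

The congruence conditions in the last two statements are those satisfied by sums in which all the primes exceed $3$. The reciprocals of the exponents in \eqref{22236} add up to $2$. Thus, like the four squares problem, this equation lies on the square-root barrier: square-root cancellation in every Weyl sum would not make the minor arcs smaller than the main term. Theorem \ref{thm2} passes the corresponding barrier for exceptional sets by an arbitrary power of $\log N$.

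The second moment argument of \cite{GP} does not suffice for these results. If $D$ has $h$ prime factors, it saves about $2^{h}$ among the multiples of $D$, and this is less than the cost of restricting to such multiples, even on average over $D$. One must then control the mean square of the complementary sequence in a residue class modulo $D$. That is possible when this sequence also consists of sums of two squares, but for \eqref{22236} we have only a bound for the unrestricted mean square. We therefore keep $h$ fixed and take moments of arbitrarily high order, which brings in Gowers norms of all orders. The known bounds for those norms weaken as the order grows, and soon fail to absorb the coefficients of our linear forms. We remove the coefficients by choosing $D$ at random and applying the concatenation theorem of Kravitz, Kuca and Leng \cite{KKL}.

As in \cite{GP}, the representations that we find are atypical, and we obtain no asymptotic formula. Nor do we obtain the bound $o(N^{1/2})$ for the exceptional set for three squares of primes, which would be the natural companion of Theorem \ref{thm2}: the cube is needed in Lemmas \ref{energy} and \ref{upper}.

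\begin{notation}
The letters $p$ and $\ell$ denote rational primes, $\epsilon$ is an arbitrarily small positive number, and $c$ is an absolute constant that may change from line to line. Implied constants may depend on $\epsilon$ and on the fixed parameters $A$, $B$, $k$, and they are ineffective. The functions $\mu,\phi,\tau$ have their usual meanings, $e(\theta)=e^{2\pi i\theta}$, and $x\sim X$ means $X<x\le 2X$. A starred sum runs over reduced residues, and $\Av$ denotes an average over a finite set. A Gaussian integer is \emph{primitive} if no rational prime divides it.
\end{notation}

\section{Outline of the proof}\label{outline}

Let $N$ be large and put
\[
 P=N^{1/2},\quad L=\log N,\quad w_0=L^3,\quad w=\exp\big((\log P)^{1/10}\big),\quad \eta=\exp(-L^{1/50}),\quad h=\lceil C_0\log L\rceil .
\]
Here $C_0\ge 30$ is an absolute constant, to be fixed in Lemma \ref{small}. In particular, $2^h\ge L^{20}$.

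Let $\Pi$ be the set of all Gaussian integers $\varpi$ whose norm is a rational prime in the interval $(\exp(L^{1/40}),\exp(L^{1/20})]$, and write $\mathcal L=\sum_{\varpi\in\Pi}|\varpi|^{-2}\asymp\log L$. Give $\varpi$ the probability $|\varpi|^{-2}/\mathcal L$. This distribution is invariant under conjugation. Choose $\varpi_1,\dots,\varpi_h\in\Pi$ independently, and for $\sigma\in\{0,1\}^h$ set
\[
 u_\sigma=\prod_{\sigma_j=0}\varpi_j\prod_{\sigma_j=1}\overline{\varpi}_j,\qquad D=|u_\sigma|^2\le\exp(L^{1/15}).
\]
We call $(\varpi_1,\dots,\varpi_h)$ \emph{separated} if the $h$ norms are distinct. This has probability $1-O(\eta)$, and it makes every $u_\sigma$ primitive. We write $\E^*$ for the expectation restricted to separated tuples.

For $x\in\Z$, let $\Lambda'(x)=\log|x|$ if $|x|$ is prime and $\Lambda'(x)=0$ otherwise, and let
\[
 \Lambda_y(x)=\prod_{\ell<y}(1-1/\ell)^{-1}\mathbf 1_{\ell\nmid x}.
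\]
For $\alpha\in\Z[i]$, put $\Psi(\alpha)=\Lambda'(\Re\alpha)\Lambda'(\Im\alpha)$ and $\Psi_y(\alpha)=\Lambda_y(\Re\alpha)\Lambda_y(\Im\alpha)$. The number $D|v|^2$ is a sum of two squares of primes whenever the average
\begin{equation}\label{decomp}
 \Av_\sigma\Psi(u_\sigma v)=\Phi_0(v)+\Phi_1(v)+\Phi_2(v)
\end{equation}
is nonzero, where
\[
 \Phi_0(v)=\Av_\sigma\Psi_{w_0}(u_\sigma v),\quad
 \Phi_1(v)=\Av_\sigma(\Psi_w-\Psi_{w_0})(u_\sigma v),\quad
 \Phi_2(v)=\Av_\sigma(\Psi-\Psi_w)(u_\sigma v).
\]
In \S\ref{moments} we bound $\Phi_0$ from below pointwise, and we bound high moments of $\Phi_1$ and $\Phi_2$. These estimates yield Theorem \ref{thm1}.

For Theorem \ref{thm2} we work directly with a set of exceptions, in the spirit of Wooley \cite{Wool}. In \S\ref{sieve} we show that, as $n$ runs over such a set of size $N^{1/6}L^{-A}$, the numbers $n-p^2-p'^3$ are often elements of $\mathcal M$ with a divisor in $\mathcal D$, and seldom coincide. None of them is a sum of two squares of primes, and in \S\ref{proofs} this is shown to contradict Theorem \ref{thm1}.

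\section{Moment estimates}\label{moments}

We first record the algebra that relates two of the $u_\sigma$. If $\sigma\ne\sigma'$, let $\gamma=\gamma(\sigma,\sigma')$ be the product of those factors of $u_\sigma$ whose index $j$ has $\sigma_j\neq\sigma'_j$. Then
\begin{equation}\label{gamma}
 u_\sigma\overline{u}_{\sigma'}=\frac{D}{|\gamma|^2}\,\gamma^2,\qquad
 2\Re(\gamma^2)\Im(\gamma^2)=\Im(\gamma^4)=-4\prod_{\zeta\in\{1,\,i,\,1+i,\,1-i\}}\Re(\zeta\gamma).
\end{equation}
For a separated tuple, $\gamma$ is primitive with odd norm exceeding $1$, so that $\Im(\gamma^4)\ne0$. Moreover, $\zeta\gamma$ is the product of any one of its random factors with a primitive Gaussian integer. The next lemma will be applied to that factor, with the others held fixed.

\begin{lemma}\label{lines}
Let $\beta\in\Z[i]$ be primitive, let $g\in\mathbb N$, and let $I$ be an arc of length $\theta$. A random $\varpi\in\Pi$ satisfies
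\[
 \mathbb P\big(g\mid\Re(\beta\varpi)\big)\ll L/g+\eta,\qquad \mathbb P(\arg\varpi\in I)\ll L\theta+\eta .
\]
\end{lemma}

\begin{proof}
The first condition defines a lattice of index $g$. Its points of norm at most $T$ either lie on a line through the origin, in which case at most two are primitive, or number $O(T/g)$. The second condition is met by $O(\theta T+T^{1/2})$ points of norm at most $T$. Now sum over dyadic ranges of $|\varpi|^2$.
\end{proof}

\begin{lemma}\label{small}
If $C_0$ is sufficiently large, there is a set of separated tuples, which we call \emph{good}, that is invariant under permutations, has probability at least $1/2$, and has the following property. For a good tuple, one has
\[
 \Phi_0(v)\gg(\log L)^{-2}
\]
for every primitive $v$ with $D|v|^2\in\mathcal M$.
\end{lemma}

\begin{proof}
Put $Q_0=w_0^{s_0}$, where $s_0$ is a large absolute constant. For odd squarefree $q\le Q_0$, let $G_q$ be the group of elements of norm $1$ in $\Z[i]/(q)$. The homomorphism $a\mapsto\overline a/a$ maps $(\Z[i]/(q))^\times$ onto $G_q$. Hence the Siegel--Walfisz theorem for $\mathbb Q(i)$ (see \cite{Gold}) gives $\E\chi(\overline\varpi/\varpi)=o(1)$, uniformly in $q\le Q_0$ and in the nontrivial characters $\chi$ of $G_q$. With $t_\sigma=u_\sigma/u_{\mathbf 0}$, it follows that
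\[
 \E\Big|\Av_\sigma\chi(t_\sigma)\Big|^2=\bigg(\E\Big|\frac{1+\chi(\overline\varpi/\varpi)}2\Big|^2\bigg)^h\le(2/3)^h .
\]
Call a separated tuple good if $|\Av_\sigma\chi(t_\sigma)|\le Q_0^{-4}$ for all such $q$ and $\chi$. There are at most $Q_0^3$ pairs $(q,\chi)$. By Markov's inequality, a tuple is good with probability $1-o(1)$ once $C_0$ is large in terms of $s_0$. For a good tuple, the proportion of $\sigma$ for which $t_\sigma$ lies in a given subset of $G_q$ differs from the density of that subset by at most $Q_0^{-2}$.

Let $\alpha=u_{\mathbf 0}v$ and $m=|\alpha|^2$. As $m\equiv2\pmod 4$, both coordinates of each $u_\sigma v=t_\sigma\alpha$ are odd. For odd $\ell<w_0$, let $g(\ell)$ be the proportion of $t\in G_\ell$ for which $t\alpha$ has a zero coordinate. If $\ell\mid m$, then $t\alpha$ is a nonzero element of norm zero modulo $\ell$, and so $g(\ell)=0$. Otherwise $t\alpha$ runs over the $\ell-(\frac{-1}{\ell})$ elements of norm $m$. At most four of these have a zero coordinate, and none does if $m$ is a quadratic non-residue. Thus $g(3)=g(5)=0$, and $g(\ell)\le\min(1/2,4/(\ell-1))$ for $\ell\ge7$. If $s_0$ is large enough, the fundamental lemma of the sieve shows that the proportion of $\sigma$ with $\Psi_{w_0}(u_\sigma v)\ne0$ is at least
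\[
 \frac12\prod_{2<\ell<w_0}(1-g(\ell))-Q_0^{-1}\gg(\log w_0)^{-4}.
\]
The nonzero value of $\Psi_{w_0}$ is $\gg(\log w_0)^2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{middle}
Let $A\in\mathbb N$, $J=2^A$ and $k=2AJ$. Then
\[
 \E^*\frac DN\sum_{\substack{|v|^2\le N/D\\ v\ \mathrm{primitive}}}\Phi_1(v)^{2k}\ll L^{-A}.
\]
\end{lemma}

\begin{proof}
In this proof, sums and products over $\ell$ are restricted to $w_0\le\ell<w$. Enlarge the sum to include all $v$ in the disc that are divisible by no such $\ell$, and expand the power as an average over $\sigma^{(1)},\dots,\sigma^{(2k)}$. Write $u_j$ for $u_{\sigma^{(j)}}$. Let $I$ be the set of indices $j$ for which $\sigma^{(j)}$ occurs only once, and let $\rho=2k-|I|$. The proportion of choices with a given $\rho$ is $O(2^{-h\rho/2})=O(L^{-10\rho})$. Since $\Psi_w,\Psi_{w_0}\le L$, the choices with $\rho>k$ contribute $O(L^{-8k})$. We fix a choice with $\rho\le k$, so that $|I|\ge k$.

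We have $\Psi_w=\Psi_{w_0}\prod_\ell(1+\xi_\ell)$, where
\[
 \xi_\ell(\alpha)=(1-1/\ell)^{-2}\mathbf 1_{\ell\nmid\Re\alpha\,\Im\alpha}-1 .
\]
To each index $j$ belong the two lines $\Re(u_jv)=0$ and $\Im(u_jv)=0$ in $\Z[i]/(\ell)$, which are distinct unless $\ell\mid D$. The function $\xi_\ell(u_jv)$ equals $-1$ on these lines and is $O(1/\ell)$ elsewhere. Multiply out the factors $\Psi_w-\Psi_{w_0}$ with index outside $I$. We obtain $O(1)$ terms, each a constant of size at most $L^\rho$ times a sum
\[
 \Sigma=\frac DN\sum_{|v|^2\le N/D}\ \prod_{j=1}^{2k}\Psi_{w_0}(u_jv)\prod_\ell\theta_\ell(v)\prod_{j\in I}\Big(\prod_\ell\big(1+\xi_\ell(u_jv)\big)-1\Big).
\]
Here $\theta_\ell$ is the indicator function of the nonzero residues modulo $\ell$ that avoid the lines of certain indices outside $I$. It suffices to prove that $\E^*|\Sigma|\ll L^{-A}$.

On multiplying out the product over $I$, we express $\Sigma$ through counts of lattice points in a disc that avoid $O(p)$ classes modulo each prime $p<w$. Evaluate these by Brun's pure sieve, truncated at $(\log L)^2$ prime factors. The moduli are $N^{o(1)}$, and the error, relative to the area of the disc, is smaller than any power of $1/L$. We may therefore treat the residues of $v$ as independent and uniformly distributed. This gives
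\[
 \Sigma\ll(\log L)^{4k}\sum_{\bigcup S_\ell=I}\ \prod_\ell|a_\ell(S_\ell)|+L^{-A},\qquad
 a_\ell(S)=\Av_{v\bmod\ell}\theta_\ell(v)\prod_{j\in S}\xi_\ell(u_jv),
\]
where the sum is over the families $(S_\ell)$ of subsets of $I$ that cover $I$.

Let $m_\ell\ge1$ be the greatest number of indices in $I$ that share a line modulo $\ell$. We have $|a_\ell(\emptyset)|\le1$, and since $\theta_\ell(0)=0$,
\begin{equation}\label{al}
 a_\ell(S)\ll\ell^{-1-\max(0,|S|-m_\ell)}\qquad(S\ne\emptyset).
\end{equation}
By \eqref{gamma}, two indices with different $\sigma$'s share a line only if $\ell\mid D\Im(\gamma^4)$. So for all but $O(L)$ primes $\ell$, we have $\ell\nmid D$ and no such coincidence occurs. For these primes, $a_\ell(S)\ll\ell^{-2}$ whenever $S\neq\emptyset$. Indeed, this follows from \eqref{al} if $|S|\ge2$. If $S=\{j\}$, then $\xi_\ell(u_jv)$ has mean zero, and it is $O(1/\ell)$ at each of the $O(\ell)$ nonzero residues where $\theta_\ell$ vanishes. Consequently
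\[
 \kappa(S):=\sum_\ell|a_\ell(S)|\ll L/w_0=L^{-2}\qquad(S\ne\emptyset).
\]
When $|S|\ge2J$, \eqref{al} also gives
\[
 \kappa(S)\ll w_0^{-J}+\eta+K,\qquad K=\sum_{\ell\nmid D,\ m_\ell\ge J}\frac1\ell .
\]
From each covering family, select distinct nonempty sets $S_1,\dots,S_r$ that cover $I$. Either $r\ge A$, or one of these sets has at least $2J$ elements. The primes that were not selected contribute at most $\exp\big(\sum_{S\ne\emptyset}\kappa(S)\big)\ll1$. Hence
\[
 \Sigma\ll(\log L)^{4k}(L^{-2A}+K)+L^{-A}.
\]

It remains to estimate $\E^*K$. Fix $\ell$ and $J$ indices in $I$. For each pair among the $J$ corresponding vectors $\sigma$, consider the last coordinate at which they differ. The projection onto the set of all these coordinates is injective on our $2^A$ vectors, so there are at least $A$ such coordinates. Choose $A$ of them, and one pair for each. If the $J$ indices share a line and $\ell\nmid D$, then $\ell\mid\Im(\gamma^4)$ for each chosen pair. Reveal $\varpi_1,\varpi_2,\dots$ in order. The $A$ events are decided at different steps, and by \eqref{gamma} and Lemma \ref{lines} each has conditional probability $O(L/w_0+\eta)=O(L^{-2})$, provided that the earlier norms are distinct. Thus $\E^*K\ll L^{-2A}\log L$, and the proof is complete.
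\end{proof}

For $\Phi_2$ we need two results from the literature. Let $f:\Z\to\mathbb R$ be supported on $[-P,P]$, and let $H_1,\dots,H_d$ be finite multisets of integers. Define
\begin{align*}
 \|f\|_{U^d}^{2^d}&=P^{-d-1}\sum_{x\in\Z}\ \sum_{\mathbf r\in\Z^d}\ \prod_{\omega\in\{0,1\}^d}f(x+\omega\cdot\mathbf r),\\
 \mathfrak B(f;H_1,\dots,H_d)&=P^{-1}\sum_{x\in\Z}\ \Av_{r_j^0,r_j^1\in H_j}\ \prod_{\omega\in\{0,1\}^d}f(x+r_1^{\omega_1}+\dots+r_d^{\omega_d}).
\end{align*}
If $|f|\le1$, then $0\le\mathfrak B\le3$.

\begin{lemma}\label{gowers}
For fixed $d\ge2$ and $B>0$, one has $\|(\Lambda'-\Lambda_w)\mathbf 1_{[-P,P]}\|_{U^d}\ll_{d,B}L^{-B}$.
\end{lemma}

Leng \cite{Leng}, using the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, proves a stronger bound when $\Lambda_w$ is corrected for a possible Siegel zero. Tao and Ter\"av\"ainen \cite{TT} show that the correction has norm $O(L^{-B})$. These authors work on $[1,P]$ with von Mangoldt's function, and our version follows by the triangle inequality.

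\begin{lemma}\label{concat}
For each $s$ there exist integers $t\ge2$ and $C\ge1$ with the following property. Let $(H_1,\dots,H_s)$ be a random tuple of finite multisets of integers, taking finitely many values, and let $(H_1^{(a)},\dots,H_s^{(a)})$, $1\le a\le t$, be independent copies of it. If $|f|\le1$ and $f$ is supported on $[-P,P]$, then
\[
 \big(\E\,\mathfrak B(f;H_1,\dots,H_s)\big)^C\ll_s\E\,\mathfrak B\Big(f;\big(H_j^{(a)}+H_j^{(b)}\big)_{j\le s,\ a<b\le t}\Big),
\]
where the sums of multisets are taken with multiplicity.
\end{lemma}

This is the concatenation theorem for general box norms of Kravitz, Kuca and Leng \cite{KKL}. It is stated there for a uniform average over a finite index set, and other distributions are obtained by repeating indices and passing to the limit. Green and Sawhney \cite{GS} applied it to a related problem on Gaussian primes.

\begin{lemma}\label{large}
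For each fixed $k\in\mathbb N$, one has
\[
 \E^*\frac DN\sum_{|v|^2\le N/D}\Phi_2(v)^{2k}\ll L^{-k}.
\]
\end{lemma}

\begin{proof}
Truncate $\Lambda'$ and $\Lambda_w$ to $[-P,P]$, which does not change the sum, and then extend the sum to all $v\in\Z[i]$. Expand the power as before. The choices in which no $\sigma^{(j)}$ occurs exactly once contribute $O(2^{-hk}L^{4k})=O(L^{-k})$. Fix any other choice, and let $\sigma$ occur exactly once. Put $f=(\Lambda'-\Lambda_w)/L$, and in the factor belonging to $\sigma$ write
\[
 (\Psi-\Psi_w)(\alpha)=Lf(\Re\alpha)\Lambda'(\Im\alpha)+L\Lambda_w(\Re\alpha)f(\Im\alpha).
\]
After collecting repeated linear forms, we are left with two terms, each $L^{4k}$ times a sum
\[
 T=\frac DN\sum_v\prod_{j=0}^sf_j\big(\Re(a_jv)\big).
\]
Here $3\le s<4k$, $f_0=f$, and the $f_j$ are bounded by $1$ and supported on $[-P,P]$. The $a_j$ are the numbers $u_{\sigma'}$ and $-iu_{\sigma'}$, as $\sigma'$ runs over the distinct vectors in our choice. We shall show that $\E^*|T|\ll L^{-B}$ for every fixed $B$.

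Let $H=\lfloor P/D\rfloor$ and $q_j=\Re(ia_0\overline a_j)$. Replace $v$ by $v+\sum_{j=1}^s ir_j\overline a_j$ and average over $1\le r_j\le H$. We may then restrict $v$ to a disc of radius $O(PD^{-1/2})$. For $j\ge1$, the factor $f_j$ does not depend on $r_j$. Hence, by $s$ applications of Cauchy's inequality, the $2^s$th power of the average over $r_1,\dots,r_s$ is at most
\[
 \Av_{1\le r_j^0,r_j^1\le H}\ \prod_{\omega\in\{0,1\}^s}f\big(x+q_1r_1^{\omega_1}+\dots+q_sr_s^{\omega_s}\big),\qquad x=\Re(a_0v).
\]
This expression is nonnegative for all $x$. Since $a_0$ is primitive, each $x$ arises from $O(P/D)$ points of the disc. H\"older's inequality now yields
\begin{equation}\label{vn}
 |T|^{2^s}\ll\mathfrak B(f;H_1,\dots,H_s),\qquad H_j=\{q_j,2q_j,\dots,Hq_j\}.
\end{equation}

We apply Lemma \ref{concat} with the random tuple conditioned to be separated, which at most doubles probabilities. Let $G$ be a fixed power of $L$. Fix $j$, and let $q,D,H,\gamma$ and $q',D',H',\gamma'$ denote $q_j$ and the associated quantities for two independent tuples. By \eqref{gamma}, either $q=\pm D$, or $\pm q$ is the real or imaginary part of $D\gamma^2/|\gamma|^2$. We claim that, with probability $1-O(L^2/G)$,
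\begin{equation}\label{generic}
 |q'|\ge D'/G,\qquad (q,q')\le4G^{16}.
\end{equation}
The first inequality fails only if $\arg\gamma'$ lies within $O(1/G)$ of a multiple of $\pi/4$, and Lemma \ref{lines} covers this event. Next, $q$ and $q'$ are nonzero and have at most $L$ prime factors each, so $(D,q')=(D',q)=1$ with probability $1-O(\eta)$. This settles the case $q=\pm D$. In the other case it shows that $(q,q')$ divides both $\Im(\gamma^4)$ and $\Im(\gamma'^4)$. If $(q,q')>4G^{16}$, then by \eqref{gamma} some pair $\Re(\zeta\gamma)$, $\Re(\zeta'\gamma')$ has a common divisor in $(G,G^2]$ or a common prime divisor exceeding $G$. By Lemma \ref{lines}, these events have probability
\[
 \ll\sum_{G<g\le G^2}(L/g+\eta)^2+L(L/G+\eta)\ll L^2/G .
\]
This proves the claim.

An integer occurs at most $H(q,q')/|q'|+1$ times in the form $qr+q'r'$ with $1\le r\le H$ and $1\le r'\le H'$. Thus, when \eqref{generic} holds, a random element of the multiset of these sums takes any given value with probability $O(G^{17}/P)$. The same is then true of the difference of two independent elements.

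Suppose that \eqref{generic} holds for all $d=s\binom t2\ge3$ multisets on the right side in Lemma \ref{concat}, and let $\mu_1,\dots,\mu_d$ be the laws of these differences. The corresponding value of $\mathfrak B$ is
\[
 P^{-1}\sum_{\mathbf r\in\Z^d}\mu_1(r_1)\cdots\mu_d(r_d)\sum_x\prod_{\omega\in\{0,1\}^d}f(x+\omega\cdot\mathbf r).
\]
For each fixed $r_1$, the sum over the other variables is nonnegative, since the $\mu_j$ are nonnegative and positive definite. So we may replace $\mu_1$ by a constant $O(G^{17}/P)$. Positive constants have the same two properties, and we may treat $\mu_2,\dots,\mu_d$ in turn. From \eqref{vn} and Lemma \ref{concat} we conclude that
\[
 (\E^*|T|)^{2^sC}\ll L^2/G+G^{17d}\|f\|_{U^d}^{2^d}.
\]
By Lemma \ref{gowers}, the right side is $O(L^2/G)$. Since $G$ is an arbitrary fixed power of $L$, the result follows.
\end{proof}

\section{Sieve estimates}\label{sieve}

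Fix $A>0$. Throughout this section, $\mathcal Z$ is a set of integers $n\in(N/2,N]$ with $n\equiv\pm2\pmod 6$, all congruent modulo $120$, whose cardinality $Z$ satisfies
\begin{equation}\label{Z}
 N^{1/6}L^{-A}\le Z\le N^{1/6}.
\end{equation}
There are integers $a_2,a_3$, coprime to $120$, such that $n-a_2^2-a_3^3\equiv50\pmod{120}$ for $n\in\mathcal Z$. Indeed, modulo $24$ we take $a_2\equiv1$ and $a_3\equiv n-3$, and modulo $5$ we choose $a_2^2\not\equiv n$ and note that cubing is a bijection. Put $X=\frac14N^{1/2}$ and $Y=\frac14N^{1/3}$. In this section $p$ and $p'$ run over the primes with
\[
 p\sim X,\quad p\equiv a_2\ (\mathrm{mod}\ 120),\qquad p'\sim Y,\quad p'\equiv a_3\ (\mathrm{mod}\ 120).
\]
Define
\[
 \nu(m)=\sum_{n\in\mathcal Z}\ \sum_{n-p^2-p'^3=m}(\log p)(\log p').
\]
This weight is supported on integers $m\in[1,N]$ with $m\equiv50\pmod{120}$.

Let $g_n(q)$ be the proportion of the pairs $(x,y)$ of reduced residues modulo $q$ that satisfy $x^2+y^3\equiv n\pmod q$. For $\ell\ge5$, Weil's theorem and Hensel's lemma give, uniformly in $n$,
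\begin{equation}\label{gn}
 g_n(\ell)=\ell^{-1}+O(\ell^{-3/2}),\qquad g_n(\ell)\le2/(\ell-1),\qquad g_n(\ell^j)=\ell^{1-j}g_n(\ell).
\end{equation}

\begin{lemma}\label{energy}
Let $b$ and $b'$ run over the multiset of the numbers $n-y^3$ with $n\in\mathcal Z$ and $y\sim Y$. Then
\[
 \sum_{b=b'}1\ll YZ,\qquad\sum_{b\ne b'}\tau(|b-b'|)^2\ll(YZ)^2L^c,\qquad\sum_m\nu(m)^2\ll NL^c.
\]
\end{lemma}

\begin{proof}
By the divisor bound, the equation $n-n'=y^3-y'^3$ has $O(YZ+Z^2N^\epsilon)$ solutions, which gives the first estimate. For the second, we use the inequality
\[
 \tau(r)^2\ll\sum_{d\mid r,\ d\le r^{1/4}}\tau(d)^c
\]
of Landreau \cite{Lan}. Let $\varrho(d)$ be the number of solutions of $y^3\equiv y'^3\pmod d$. By Cauchy's inequality, the congruence $y^3-y'^3\equiv n-n'\pmod d$ has at most $\varrho(d)$ solutions. Since $\varrho(\ell)\le3\ell$ and $\varrho(\ell^j)\ll\ell^{4j/3}$, the second sum is
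\[
 \ll(YZ)^2\sum_{d\le N^{1/4}}\tau(d)^c\varrho(d)d^{-2}\ll(YZ)^2L^c.
\]
Finally, $x^2-x'^2=b-b'$ has $O(X)$ solutions with $x,x'\sim X$ if $b=b'$, and at most $\tau(|b-b'|)$ otherwise. As $YZ\le N^{1/2}$, the third estimate follows.
\end{proof}

\begin{lemma}\label{level}
For fixed $\delta,B>0$, one has
\[
 \sum_{\substack{q\le N^{1/2-\delta}\\(q,30)=1}}\mu(q)^2\bigg|\sum_{q\mid m}\nu(m)-\frac{XY}{32^2}\sum_{n\in\mathcal Z}g_n(q)\bigg|\ll_\delta XYZL^{-B}.
\]
\end{lemma}

\begin{proof}
All moduli in this proof are squarefree, coprime to $30$, and at most $Q=N^{1/2-\delta}$. Note that $\phi(120)=32$. For $(a,q)=1$ put
\[
 \Delta_2(q,a)=\sum_{p\equiv a\,(q)}\log p-\frac X{32\phi(q)},\qquad
 \Delta_3(q,a)=\sum_{p'\equiv a\,(q)}\log p'-\frac Y{32\phi(q)}.
\]
The Barban--Davenport--Halberstam theorem \cite[Chapter 17]{IK} gives, for every fixed $B'$,
\begin{equation}\label{bdh}
 \sum_{q\le Q}\sideset{}{^*}\sum_a\Delta_2(q,a)^2\ll X^2L^{-B'},\qquad
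 \sum_{q\le N^{1/4}}\sideset{}{^*}\sum_a\Delta_3(q,a)^2\ll Y^2L^{-B'}.
\end{equation}
Let $\beta(q,a)$ be the sum of $\log p'$ over the pairs $(n,p')$ with $n-p'^3\equiv a^2\pmod q$. Since $p>Q$, we have
\[
 \sum_{q\mid m}\nu(m)=\sideset{}{^*}\sum_{a\bmod q}\Big(\frac X{32\phi(q)}+\Delta_2(q,a)\Big)\beta(q,a).
\]
By Lemma \ref{energy} and \eqref{Z},
\[
 \sum_{q\le Q}\sideset{}{^*}\sum_a\beta(q,a)^2\le L^2\sum_{q\le Q}\tau(q)\sum_{b\equiv b'\,(q)}1\ll L^c\big(QYZ+(YZ)^2\big)\ll(YZ)^2L^c.
\]
Cauchy's inequality and \eqref{bdh} show that the contribution of $\Delta_2$ is acceptable.

Next, write
\[
 K(\theta)=\sum_{n\in\mathcal Z}e(-n\theta),\qquad F(\theta)=\sum_{p'}(\log p')e(p'^3\theta),\qquad S_j(r,a)=\sideset{}{^*}\sum_{x\bmod r}e(ax^j/r).
\]
By orthogonality,
\[
 \frac1{\phi(q)}\sideset{}{^*}\sum_{a\bmod q}\beta(q,a)=\frac1q\sum_{r\mid q}\ \sideset{}{^*}\sum_{a\bmod r}\frac{S_2(r,a)}{\phi(r)}K(a/r)F(a/r).
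\]
If $F(a/r)$ is replaced by $F^*(a/r)=YS_3(r,a)/(32\phi(r))$, the right side becomes $\frac Y{32}\sum_ng_n(q)$. Since $|S_j(r,a)|\le\tau(r)^2r^{1/2}$ for $j=2,3$, it remains to show that
\begin{equation}\label{rsum}
 \sum_{r\le Q}\tau(r)^3r^{-3/2}\sideset{}{^*}\sum_{a\bmod r}\big|K(a/r)\big|\,\big|F(a/r)-F^*(a/r)\big|\ll YZL^{-B-1}.
\end{equation}

For $r\le N^{1/4}$, we use $|K|\le Z$, Cauchy's inequality and Parseval's identity. Cubing is at most $\tau(r)^2$-to-one modulo $r$, so the inner sum is at most $Zr\tau(r)\big(\sum_a^*\Delta_3(r,a)^2\big)^{1/2}$. By Cauchy's inequality and \eqref{bdh}, these $r$ contribute $O(YZL^{c-B'/2})$.

For $r\sim R$, with $N^{1/4}\le R\le Q$, orthogonality and the divisor bound give
\[
 \sum_{r\sim R}\sideset{}{^*}\sum_a|K(a/r)|^2\ll N^\epsilon RZ(R+Z),\qquad
 \sum_{r\sim R}\sideset{}{^*}\sum_a\big(|F(a/r)|^2+|F^*(a/r)|^2\big)\ll N^\epsilon RY(R+Y).
\]
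This range therefore contributes
\[
 \ll N^\epsilon YZ\Big(\frac R{YZ}+\frac1Y+\frac1Z+\frac1R\Big)^{1/2}.
\]
By \eqref{Z}, this saves a power of $N$, and \eqref{rsum} follows.
\end{proof}

From now on, $\mathcal D$ is any set of integers that satisfies \eqref{recip} and the conditions on size and prime factors in Theorem \ref{thm1}. For $D\in\mathcal D$, we have $\phi(D)\asymp D$ and, by \eqref{gn}, $Dg_n(D)=1+o(1)$.

\begin{lemma}\label{upper}
Fix $0<\delta\le10^{-4}$ and put $z=N^{1/2-3\delta}$. For $D\in\mathcal D$, let $\mathcal T_D$ be the set of integers $2Da\ell_1\ell_2$ in which $z\le\ell_1\le\ell_2$ and all prime factors of $a$ are $1$ modulo $4$. For large $N$, one has
\[
 \sum_{m\in\mathcal T_D}\nu(m)\ll\delta^{3/2}XYZD^{-1}L^{-1/2},
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
We may assume that $\ell_1\le N^{1/2}$ and $a\le N^{6\delta}$. Fix $n$, $a$ and $\ell_1$. The curve $x^2+y^3=n$ is absolutely irreducible modulo $\ell_1$. It has $W=\ell_1+O(\ell_1^{1/2})$ points, and the sum over it of any nontrivial additive character of $\mathbb F_{\ell_1}^2$ is $O(\ell_1^{1/2})$ (see Bombieri \cite{Bom}). Let $r\le N^{1/500}$. By completion of sums, the number of pairs $x\sim X$, $y\sim Y$ in given residue classes modulo $r$, with $\ell_1\mid n-x^2-y^3$, is
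\begin{equation}\label{curve}
 \frac{XYW}{r^2\ell_1^2}+O\big((1+X/\ell_1)\ell_1^{1/2}L^2\big)=\frac{XYW}{r^2\ell_1^2}+O\big(N^{1/4+4\delta}\big).
\end{equation}

Consider the pairs with $(xy,Da)=1$ and $Da\ell_1\mid n-x^2-y^3$. We sift $xy(n-x^2-y^3)$ by the primes $\ell\nmid Da$ that lie between a large absolute constant and $N^{1/2000}$, using an upper bound sieve of level $N^{1/1000}$. The pairs $(p,p')$ that we wish to count all survive. The proportion of classes removed by $\ell$ is $3/\ell+O(\ell^{-3/2})$. Since $Da\le N^{1/1000}$, \eqref{curve} applies, and the total remainder is $O(N^{0.26})$. By \eqref{gn}, we have $g_n(Da)\ll1/(Da)$. Hence the number of survivors is
\[
 \ll\frac{XY}{\ell_1}\,g_n(Da)\Big(\frac{\phi(Da)}{Da}\Big)^2\Big(\frac{Da}{\phi(Da)L}\Big)^3+N^{0.26}\ll\frac{XY}{D\phi(a)\ell_1L^3}.
\]
Multiply by $L^2$ and sum over $n$, $a$ and $\ell_1$. Mertens' estimates give $\sum_a1/\phi(a)\ll(\delta L)^{1/2}$ and $\sum_{\ell_1}1/\ell_1\ll\delta$, and the lemma follows.
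\end{proof}

We combine the last two lemmas by the method that Iwaniec \cite{Iw} used for primes of the form $x^2+y^2+1$. The half-dimensional sieve is also combined with highly composite moduli in \cite{Sun}.

\begin{lemma}\label{lower}
One has
\[
 \sum_{D\in\mathcal D}\ \sum_{\substack{m\in\mathcal M\\ D\mid m}}\nu(m)\gg XYZL^{-c_0-1/2}.
\]
\end{lemma}

\begin{proof}
Let $\delta$ and $z$ be as in Lemma \ref{upper}, and let $\mathcal P$ be the product of the primes $\ell\equiv3\pmod4$ with $7\le\ell<z$. Let $\lambda_d$ be the lower bound weights of the half-dimensional sieve of level $N^{1/2-2\delta}=z^s$, so that $1+2\delta\le s\le2$. They are bounded by $1$, are supported on divisors $d\le z^s$ of $\mathcal P$, and do not depend on $n$. By \eqref{gn} and \cite[Theorem 11.13 and Chapter 14]{FI}, uniformly in $n$,
\[
 \sum_d\lambda_dg_n(d)\ge\big(\mathfrak f(s)+o(1)\big)\prod_{\ell\mid\mathcal P}(1-g_n(\ell)),\qquad
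 \mathfrak f(s)\asymp\int_1^s\frac{dt}{\sqrt{t(t-1)}}\gg\delta^{1/2}.
\]
The product is $\asymp L^{-1/2}$. The numbers $Dd$ are distinct, squarefree, coprime to $30$ and at most $N^{1/2-\delta}$. Thus Lemma \ref{level}, with $B=c_0+1$, and \eqref{recip} give
\begin{equation}\label{sifted}
 \sum_{D\in\mathcal D}\ \sum_{\substack{D\mid m\\(m,\mathcal P)=1}}\nu(m)\ge\sum_{D\in\mathcal D}\sum_d\lambda_d\sum_{Dd\mid m}\nu(m)\gg\delta^{1/2}XYZL^{-1/2}\sum_{D\in\mathcal D}\frac1D
\end{equation}
for large $N$, with an absolute implied constant.

Every $m$ counted on the left is $50$ modulo $120$. So $3\nmid m$ and $m/2\equiv1\pmod4$, and the number of prime factors of $m$ that are $3$ modulo $4$, counted with multiplicity, is even. As $z^4>N$, this number is $0$ or $2$. In the first case $m\in\mathcal M$, and in the second $m\in\mathcal T_D$. If $\delta$ is a sufficiently small absolute constant, Lemma \ref{upper} shows that the second case accounts for at most half of the lower bound \eqref{sifted}. Another appeal to \eqref{recip} completes the proof.
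\end{proof}

\section{The proofs of Theorems \ref{thm1} and \ref{thm2}}\label{proofs}

\subsection{Two squares}

Let $\mathcal D$ be the set of the values of $D$ given by the good tuples of Lemma \ref{small}. Its elements have the size and the prime factors required in Theorem \ref{thm1}. A tuple with a given value of $D$ has probability $\mathcal L^{-h}/D$. Each $D\in\mathcal D$ arises from at least $h!$ and at most $8^hh!$ good tuples. Since $h\asymp\mathcal L\asymp\log L$, Stirling's formula gives
\begin{equation}\label{stirling}
 L^{-c}\le h!\,\mathcal L^{-h}\le8^hh!\,\mathcal L^{-h}\le L^c.
\end{equation}
The good tuples have total probability at least $1/2$, and \eqref{recip} follows.

Let $\mathcal F$ be the set of $m\in\mathcal M\cap[1,N]$ that have a divisor in $\mathcal D$ and are not sums of two squares of primes. Take $m\in\mathcal F$ and a good tuple with $D\mid m$. Then $m/D$ is twice a product of primes congruent to $1$ modulo $4$, so $m=D|v|^2$ for some primitive $v$. The average \eqref{decomp} vanishes, and by Lemma \ref{small},
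\begin{equation}\label{deviation}
 |\Phi_1(v)|+|\Phi_2(v)|\gg(\log L)^{-2}.
\end{equation}
Let $V$ be the number of primitive $v$, with $|v|^2\le N/D$, that satisfy \eqref{deviation}. Counting $h!$ good tuples for each $m\in\mathcal F$, we find that
\[
 h!\,\mathcal L^{-h}|\mathcal F|\le\E^*(DV).
\]
For any $A\in\mathbb N$, apply Markov's inequality together with Lemmas \ref{middle} and \ref{large}, taking $k=2^{A+1}A$ in both. This gives
\[
 \E^*(DV)\ll NL^{-A}(\log L)^{4k}.
\]
By \eqref{stirling}, we obtain $|\mathcal F|\ll NL^{c-A}$, where $c$ is absolute and $A$ is arbitrary. This proves Theorem \ref{thm1}.

\subsection{Three squares and a cube}

Fix $A>0$, and suppose that for some large $N$ the interval $(N/2,N]$ contains more than $240N^{1/6}L^{-A}$ of the integers counted by $E(N)$. Then we may choose a set $\mathcal Z$ of these integers that lies in one class modulo $120$ and satisfies \eqref{Z}. Define $\nu$ as in \S\ref{sieve}. No integer $m$ with $\nu(m)\ne0$ is a sum of two squares of primes, for otherwise some $n\in\mathcal Z$ would be a sum of three squares and a cube of primes. Thus every $m$ that contributes to the sum in Lemma \ref{lower} belongs to $\mathcal F$, and it is counted at most $\tau(m)$ times. By H\"older's inequality and Lemma \ref{energy},
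\[
 NL^{-A-c_0-1/2}\ll\sum_{m\in\mathcal F}\nu(m)\tau(m)
 \le\Big(\sum_m\nu(m)^2\Big)^{1/2}\Big(\sum_{m\le N}\tau(m)^4\Big)^{1/4}|\mathcal F|^{1/4}
 \ll N^{3/4}L^c|\mathcal F|^{1/4}.
\]
Hence $|\mathcal F|\gg NL^{-4A-c}$, which contradicts Theorem \ref{thm1} when $N$ is large. Therefore
\[
 E(N)-E(N/2)\ll N^{1/6}L^{-A},
\]
and Theorem \ref{thm2} follows on summing over dyadic intervals.

\end{document}
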